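# Soliton resolution for generic radial nonlinear Schrödinger equations in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $i\partial_tu+\Delta u=Vu-f(|u|^2)u$ on $\mathbb R^3$ for a Baire generic pair $(V,f)$. The admissible pairs include arbitrarily small smooth perturbations of the focusing cubic equation. We prove that every radial $H^1$ solution either blows up in finite time or decomposes into one standing wave, a free wave, and an error tending to zero in $\dot H^1$. There is no smallness condition, a priori bound, or spectral hypothesis. The main step is a Liouville theorem: for a generic equation, every nonradiative solution is a standing wave.

## 1. Introduction

Schlag [Sc] constructed, under spectral hypotheses, a codimension-one manifold of solutions of $i\partial_tu+\Delta u=-|u|^2u$ on $\mathbb R^3$ that split into a ground state soliton and a free wave. He asked what happens to data off this manifold. The general form of that question is the soliton resolution conjecture. For radial data it predicts that a solution which does not blow up splits into a standing wave and a free wave. We prove this for generic equations of the form

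$$i\partial_tu+\Delta u=N(u):=V(x)u-f(|u|^2)u,\qquad x\in\mathbb R^3.\tag{1.1}$$

### Results

Fix a real $f_*\in C^\infty([0,\infty))$ with $f_*(0)=0$ and $f_*'$ bounded. Assume that either $f_*(s)-s$ is bounded or $f_*$ is bounded above. Examples are the focusing cubic $f_*=s$, the defocusing cubic $f_*=-s$, and the saturable $f_*=s/(1+s)$.

Let $\mathcal P$ be the set of real pairs $(V,f)$ such that $V$ is a radial Schwartz function, $f-f_*$ is a Schwartz function on $[0,\infty)$, and $f(0)=0$. In the Schwartz topology, $\mathcal P$ is separable and completely metrizable. The conserved energy is

$$E(u)=\int |\nabla u|^2+V|u|^2-F(|u|^2)\,dx,\qquad F(s)=\int_0^sf.$$

A *standing wave* is a solution $e^{i(\omega t+\theta_0)}Q$, where $Q\in H^1$ is real, radial, possibly zero, and

$$-\Delta Q+\omega Q+N(Q)=0.\tag{1.2}$$

There is a dense $G_\delta$ set $\mathcal G\subset\mathcal P$ for which both of the following theorems hold.

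**Theorem 1 (soliton resolution).** *Let $(V,f)\in\mathcal G$, and let $u\in C([0,\infty);H^1)$ be any radial solution of (1.1). Then $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$. Moreover, there are $u_+\in H^1$, a standing wave $e^{i\omega t}Q$, and a real $C^1$ function $\theta$ with $\theta'(t)\to\omega$, such that*

$$\lim_{t\to\infty}\big\|u(t)-e^{i\theta(t)}Q-e^{it\Delta}u_+\big\|_{\dot H^s}=0\qquad\text{for all }0<s\le1,$$

*and $E(u)=E(Q)+\|\nabla u_+\|_2^2$.*

**Theorem 2 (Liouville theorem).** *Let $(V,f)\in\mathcal G$. Let $u$ be a radial solution on $\mathbb R$, bounded in $H^1$, with $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to\pm\infty$. Then $u$ is a standing wave. In particular, every radial solution on $\mathbb R$ with precompact orbit in $H^1$ is a standing wave.*

Genericity concerns only the equation, not the data. If $f_*$ is bounded above, all solutions are global, so Theorem 1 describes every radial $H^1$ solution. If $f_*=s$, then $\mathcal G$ accumulates at Schlag's equation, and finite-time blow-up is the only alternative to resolution.

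Some equations must be excluded. If $f$ vanishes near $0$ and $-\Delta+V$ has two radial bound states, their small superpositions contradict both conclusions.

### Previous results

*Near the ground state.* Beceanu [Be] extended Schlag's construction to $\dot H^{1/2}$. Nakanishi and Schlag [NS] classified the radial dynamics up to slightly above the ground state energy. The absence of embedded eigenvalues assumed in [Sc] is now a theorem of D. Li and Yang, extended to all energy-subcritical powers by T. Kim; see [Ki] and its references.

*Large data.* Tao [T1] showed that a radial solution of the cubic equation that is *assumed* bounded in $H^1$ is the sum of a free wave, a smooth weakly localized part, and an $o_{\dot H^1}(1)$ error. In higher dimensions he obtained compact attractors [T2, T3]. Liu–Soffer [LS] and Soffer–Wu [SW] proved such decompositions for general interactions; see also [A1, A2] for recent related work. The theorems of [T1–T3, LS, SW] do not identify the localized part, which could be quasi-periodic or chaotic.

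*Other equations.* Resolution is known for models with special structure, such as radial energy-critical waves [DKM, JL] and the integrable Benjamin–Ono equation [GGM]. Komech conjectured attraction to solitary waves for generic $U(1)$-invariant equations [Ko]. This was proved for certain finite-rank nonlinearities, such as a point oscillator [KK].

Compared with [T1], Theorem 1 identifies the localized part, proves convergence to a single profile, and removes the boundedness assumption, for generic equations. To my knowledge it is the first resolution theorem, with no restriction on the size of the data, for equations (1.1) that have nontrivial standing waves.

*Scope.* We do not decide whether a prescribed pair, such as $V=0$, $f=s$, satisfies the conclusions. We use radial symmetry throughout. As in [T1], the error is bounded in $L^2$, but we do not prove that it tends to zero there.

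### The idea

Limits of time translates of $u$ emit no radiation. Suppose the modulus of such a limit depends on time. Then some level sphere $\{|u|^2=s_0\}$ crosses a fixed sphere $\{|x|=r_0\}$ transversally, with $r_0$ and $s_0$ rational.

Add a narrow bump to $f$ at $s_0$. This places a source on the moving level sphere. Also add a jump to a high derivative of $V$ at $r_0$. We show that the source must radiate when it crosses the jump. The estimate is uniform over all solutions having such a crossing, so we never need to continue a solution under a perturbation of the equation. Baire's theorem then excludes all crossings.

The mechanism resembles the transition radiation of Ginzburg and Frank, and the principle that corners always scatter [BPS]. The reduction to nonradiative limits follows the strategy of [KK, DKM]. The generic destruction of periodic solutions by radiation goes back to Sigal [Si]. We also use a simple form of Bony's paralinearization, and the double Duhamel argument as in [T2].

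## 2. Nonradiative solutions

Write $\langle x\rangle=(1+|x|^2)^{1/2}$. Call a real pair $(V,f)$ *$\Lambda$-admissible* if $V$ is radial and $C^1$, $f$ is smooth, and

$$\langle x\rangle^4(|V|+|\nabla V|)\le\Lambda,\qquad f(0)=0,\qquad |f'|\le\Lambda .$$

We use the standard local theory [Ca, Ch. 4]. Data of $H^1$ norm at most $A$ give a solution in $C_tH^1$ for $|t|\le\delta(A,\Lambda)$. It is bounded in $L^\infty_tH^1\cap L^{8/3}_tW^{1,4}$ by $C(A,\Lambda)$, is unique in $L_t^\infty H^1$, and conserves mass and energy. Recall that $W^{1,4}(\mathbb R^3)\subset L^\infty$.

For radial $u$ put $r=|x|$, $v=ru$, $\rho=|u|^2$ and $D=i\partial_t$, so that $De^{-i\tau t}=\tau e^{-i\tau t}$. The equation becomes

$$(D+\partial_r^2)v=G:=(V-f(\rho))v.\tag{2.1}$$

Extend $v$ oddly to $r\in\mathbb R$. The map $u\mapsto v$ is a multiple of an isometry in both $L^2$ and $\dot H^1$, and it intertwines the free evolutions. In particular $\|v\|_\infty^2\lesssim\|u\|_2\|\nabla u\|_2$.

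A *weak solution* on an interval $I$ is a radial distributional solution, weakly continuous in $L^2$, with finite *size*

$$\sup_{t\in I}\|u(t)\|_2+\sup_T\|\nabla u\|_{L^2((I\cap[T,T+1])\times\mathbb R^3)}.$$

It is *nonradiative* if $I=\mathbb R$ and $e^{-it\Delta}u(t)\rightharpoonup0$ in $L^2$ as $t\to\pm\infty$.

A weak solution satisfies $\|N(u)\|_1\lesssim1+\|\nabla u\|_2^{3/2}$. For Schwartz $\varphi$, Duhamel's formula and the $|t|^{-3/2}$ dispersive estimate give

$$\big|\langle u(t),e^{it\Delta}\varphi\rangle-\langle u(t'),e^{it'\Delta}\varphi\rangle\big|\le C|t|^{-1/2}\|\varphi\|_1\tag{2.2}$$

whenever $1\le t\le t'$ or $t'\le t\le-1$. Here $C$ depends only on $\Lambda$ and the size. Thus a weak solution on $[0,\infty)$ has a weak limit $u_+=\lim_{t\to\infty}e^{-it\Delta}u(t)$.

**Lemma 2.1.** *Suppose that one of the following holds.*

*(a) The $u_j$ are nonradiative solutions of bounded size for $\Lambda$-admissible pairs converging locally uniformly to an admissible pair $(V,f)$.*

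*(b) $u_j=u(t_j+\cdot)$, where $t_j\to\infty$ and $u$ is a weak solution for $(V,f)$ on $[0,\infty)$.*

*Then a subsequence converges, weakly in $L^2$ at every time and strongly in $L^3_{\rm loc}(\mathbb R^{1+3})$, to a nonradiative solution for $(V,f)$. On a compact interval where the $u_j$ are bounded in $H^1$, the convergence holds in $C_tL^4$.*

*Proof.* The derivatives $\partial_tu_j$ are bounded in $L^{4/3}_{\rm loc}H^{-2}$. The Arzelà–Ascoli and Aubin–Lions theorems give weak convergence at every time and strong convergence in $L^2_{\rm loc}$. Since $u_j$ is bounded in $L^{10/3}_{\rm loc}$, it converges in $L^3_{\rm loc}$. The limit $U$ is therefore a weak solution.

We claim that $|\langle U(t),e^{it\Delta}\varphi\rangle|\le C|t|^{-1/2}\|\varphi\|_1$ for $|t|\ge1$. In case (a), let $t'\to\pm\infty$ in (2.2) for $u_j$, and then let $j\to\infty$. In case (b), take $t'=-t_j$ or $t'\to\infty$. The second pairing in (2.2) becomes $\langle u(0),e^{-it_j\Delta}\varphi\rangle$ or $\langle u_+,e^{-it_j\Delta}\varphi\rangle$, and both tend to zero. So $U$ is nonradiative.

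The last assertion follows from the resulting bound on $\partial_tu_j$ in $H^{-1}$ and the compactness of $H^1_{\rm rad}\subset L^4$. ∎

## 3. Regularity in time

A nonradiative solution has about as many time derivatives as $f$ has derivatives.

**Lemma 3.1.** *Let $(V,f)$ be $\Lambda$-admissible, let $u$ be nonradiative of size at most $\Lambda$, and let $m\ge3$.*

*(a) For $a>0$, we have $|v|\le C(a,\Lambda)$ on $\mathbb R\times[a,\infty)$. The derivatives $\partial_t^j\partial_r^lv$ with $j\le m-1$, $l\le2$ are bounded on $\mathbb R\times[2a,\infty)$. The bounds depend only on $a,m,\Lambda$ and $\|f\|_{C^m[0,s_a]}$, where $s_a=\sup_{t,\,r\ge a}\rho$.*

*(b) Suppose also that $\|u(t)\|_{H^1}\le\Lambda$ for $|t|\le\delta$. Then $\partial_t^ju$ and $\partial_t^j\partial_r^lv$, with $j\le m-2$, $l\le2$, are bounded for $|t|\le\delta/2$, $r>0$, and $u$ is continuous there up to $r=0$. For given $\delta,m,\Lambda$, the bounds are uniform for $f$ in bounded subsets of $C^m_{\rm loc}([0,\infty))$.*

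*Proof.* Fix an even real $\chi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $\chi(\tau)=1_{\tau>0}(\chi_0(\tau/2)-\chi_0(\tau))$. For dyadic $\lambda\ge1$ let $\Pi_\lambda^\pm=\chi(\pm D/\lambda)$ and $\Pi_\lambda=\Pi^+_\lambda+\Pi^-_\lambda$. For noninteger $\sigma>0$,

$$\|z\|_{C^\sigma(\mathbb R)}\simeq\|\chi_0(D)z\|_\infty+\sup_\lambda\lambda^\sigma\|\Pi_\lambda z\|_\infty .$$

We will also use

$$\int_a^\infty\langle y\rangle^2|G(t,y)|\,dy\lesssim_a1+\|v(t)\|_\infty.\tag{3.1}$$

The right side is bounded in $L^4([T,T+1])$, uniformly in $T$.

**Positive frequencies.** The convolution kernel of $\Pi^+_\lambda D^{-1/2}\sin(yD^{1/2})$ is

$$\mathcal K_{\lambda,y}(t)=\frac1\pi\int_0^\infty e^{-i\xi^2t}\sin(y\xi)\chi(\xi^2/\lambda)\,d\xi .$$

Use van der Corput's lemma, and integrate by parts when $|y|\le c\lambda^{1/2}|t|$. This gives

$$|\mathcal K_{\lambda,y}(t)|\lesssim|t|^{-1/2}\min\Big(1,\frac{\langle y\rangle}{\lambda^{1/2}|t|}\Big)^2,\qquad \|\mathcal K_{\lambda,y}\|_1\lesssim\lambda^{-1/4}\langle y\rangle^{1/2}.\tag{3.2}$$

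We claim that for $r>0$,

$$\Pi^+_\lambda v(\cdot,r)=\int_r^\infty\mathcal K_{\lambda,y-r}*G(\cdot,y)\,dy.\tag{3.3}$$

Let $\phi$ be the Schwartz function such that $\int z\bar\phi\,dt=(\Pi_\lambda^+z)(t_0)$ for all $z$. Put $\Psi(t,y)=D^{-1/2}\sin((y-r)D^{1/2})\phi(t)$. This is a free Schrödinger wave on the line, with $\Psi(t,r)=0$ and $\Psi_y(t,r)=\phi(t)$. Hence

$$i\frac d{dt}\int_r^\infty v\bar\Psi\,dy=\int_r^\infty G\bar\Psi\,dy-v(t,r)\bar\phi(t).$$

Split $\Psi=\Psi_++\Psi_-$ according to the sign of the spatial frequency. These frequencies avoid zero, so $1_{y>r}\Psi-\Psi_\pm\to0$ in $L^2(\mathbb R)$ as $t\to\pm\infty$. Since $u$ is nonradiative, $\int_r^\infty v\bar\Psi\,dy\to0$ at both ends. Integration in $t$ gives (3.3). The integrals converge absolutely by (3.1) and (3.2).

**Negative frequencies.** Let $\mathcal E_\lambda(\cdot,y)$ be the kernel of $-\frac12\Pi_\lambda^-|D|^{-1/2}e^{-|y||D|^{1/2}}$. Then, with space-time convolution,

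$$\Pi_\lambda^-z=\mathcal E_\lambda*(D+\partial_r^2)z,\qquad |\partial_y^l\mathcal E_\lambda(t,y)|\lesssim\lambda^{(1+l)/2}\langle\lambda t\rangle^{-3}e^{-c\lambda^{1/2}|y|}\quad(l=0,1).\tag{3.4}$$

Given $0<a<b$, take $z=\zeta(r)v$, where $\zeta=0$ for $r\le a$ and $\zeta=1$ for $r\ge(a+b)/2$. The source is $\zeta G+2\partial_r(\zeta'v)-\zeta''v$. At points $r\ge b$, its last two terms contribute $O(\lambda^{-\infty})$, meaning $O(\lambda^{-M})$ for every $M$.

**Proof of (a).** Put $k_\lambda(t)=|t|^{-1/2}\langle\lambda^{1/2}t\rangle^{-2}$. Then $|\mathcal K_{\lambda,y}|\lesssim\langle y\rangle^2k_\lambda$ and $|\mathcal E_\lambda|\lesssim k_\lambda$, while

$$\sum_{n\in\mathbb Z}\|k_\lambda\|_{L^{4/3}[n,n+1]}\lesssim\lambda^{-1/8}.$$

By (3.1), (3.3) and (3.4), $|\Pi_\lambda v|\lesssim\lambda^{-1/8}$ for $r\ge b$. The $L^4_tL^\infty_r$ bound also controls $\chi_0(D)v$. So $v(\cdot,r)$ is bounded in $C^{1/8}$ for $r\ge b$, for any $b>0$.

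We now use the tame composition estimate [Hö, Appendix A]. If $\|z\|_\infty=1$ and $0<\sigma<m$, then $\|H(z)\|_{C^\sigma}\lesssim\|H\|_{C^m(\{|z|\le1\})}\|z\|_{C^\sigma}$. Apply it to $z=u(\cdot,r)/d$ and $H(z)=d^{-2}f(d^2|z|^2)z$, where $d=\|u(\cdot,r)\|_\infty$. This gives

$$\|G(\cdot,r)\|_{C^\sigma}\lesssim\big(\langle r\rangle^{-4}+\|u(\cdot,r)\|_\infty^2\big)\|v(\cdot,r)\|_{C^\sigma}.\tag{3.5}$$

Formulas (3.3) and (3.4), with the kernel bounds for a slightly wider cutoff, give

$$\sup_{r\ge b}\|\Pi_\lambda v(\cdot,r)\|_\infty\lesssim\lambda^{-1/4}\int_a^\infty\langle y\rangle^{1/2}\|\Pi_\lambda G(\cdot,y)\|_\infty\,dy+O(\lambda^{-\infty}).$$

The factor in (3.5) is $O(\langle r\rangle^{-2})$. So a $C^\sigma$ bound for $r\ge a$, with $\sigma\in\frac18+\frac14\mathbb N_0$ and $\sigma<m$, gives a $C^{\sigma+1/4}$ bound for $r\ge b$. Finitely many steps, with radii between $a$ and $2a$, reach $C^{m+1/8}$. The identity $v_{rr}=G-Dv$ and interpolation in $r$ finish (a).

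**Proof of (b).** Now let $z=\beta(t)\zeta(r)v$. Here $\beta\in C_c^\infty(-\delta,\delta)$, and $\zeta\in C_c^\infty(-2,2)$ is even and equals $1$ on $[-1,1]$. Then

$$(D+\partial_r^2)z=H:=\beta\zeta G+i\beta'\zeta v+\beta(2\zeta'v_r+\zeta''v).$$

By (a), the last term is bounded in $C_t^{m-1}$ and is Lipschitz in $r$. The radial function $z/r$ solves the Schrödinger equation on $\mathbb R^3$ with source $H/r$, and

$$\|H(t)/r\|_{W^{1,4/3}(\mathbb R^3)}\lesssim1+\|u(t)\|_8^2\lesssim1+\|u(t)\|_\infty^{1/2}.$$

The right side is bounded in $L^{16/3}(-\delta,\delta)$ by the local theory. Also $\|e^{it\Delta}\|_{L^{4/3}\to L^4}\lesssim|t|^{-3/4}\in L^{16/13}_{\rm loc}$. Hence $z/r$ is bounded in $W^{1,4}$, and $u$ is bounded on compact subintervals of $(-\delta,\delta)$.

Since $z$ has compact support, (3.3) and (3.4) apply to $z$ and $H$. They give $\|\Pi_\lambda z\|_\infty\lesssim\lambda^{-1/4}\|\Pi_\lambda H\|_\infty$. Iterate as before, with nested time cutoffs and with (3.5) on intervals. This bounds $v(\cdot,r)$ in $C^{m-1+1/8}([-\delta/2,\delta/2])$, uniformly in $r>0$. The conclusion follows from $v_{rr}=G-Dv$ and $u(t,r)=\int_0^1v_r(t,\vartheta r)\,d\vartheta$. ∎

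## 4. A crossing forces radiation

Let $r_0,s_0>0$ and $n\in\mathbb N$. A nonradiative solution has *type* $(r_0,s_0,n)$ if its size is at most $n$, if $\|u(t)\|_{H^1}\le n$ for $|t|\le1/n$, and if

$$\begin{gathered}\rho(0,r_0)=s_0,\qquad|\rho_t(0,r_0)|\ge1/n,\\ |\rho(0,r)-s_0|+\min\big(r,|\rho_r(0,r)|\big)\ge1/n\quad\text{for all }r>0.\end{gathered}\tag{4.1}$$

Fix $\eta\in C_c^\infty(-1,1)$ with $\eta\ge0$ and $\int\eta=1$. Square brackets denote a jump, that is, the right limit minus the left limit.

**Proposition 4.1.** *Fix $r_0,s_0,n$ and an integer $k\ge2$, and put $m=4k+30$. Let $(V,f_0)$ be admissible. Suppose $V$ is $C^{k-1}$, is smooth on $[0,r_0]$ and on $[r_0,\infty)$, and has jump $\kappa=[\partial_r^kV]\neq0$ at $r_0$. Put*

$$g_h(s)=h^m\eta\big((s-s_0)/h\big).$$

*Then there are arbitrarily small $h>0$ for which $(V,f_0+g_h)$ has no solution of type $(r_0,s_0,n)$.*

*Proof.* Let $\lambda\to\infty$ through values with $r_0\sqrt\lambda\in\frac\pi2+2\pi\mathbb N$, and set

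$$\mu=\lambda^{3/4},\qquad h=\lambda^{-5/4},\qquad K=4k+9 .$$

Suppose that for each large $\lambda$ there is a solution $u$ of the given type. All bounds below are independent of $\lambda$ and of this solution. We will evaluate one integral in two incompatible ways.

**Step 1: uniform bounds and level curves.** The functions $f_0+g_h$ are bounded in $C^m_{\rm loc}$ and equal $f_0$ on $[0,s_0/2]$. Lemma 3.1 gives the following facts.

(i) For $j\le m-2$, $\partial_t^ju$ is bounded on $|t|\le1/(2n)$, $r>0$.

(ii) There is a fixed $R>2r_0$ with $\rho\le s_0/2$ for $r\ge R/2$. Time derivatives of *every* order of $v(\cdot,R)$ and $v_r(\cdot,R)$ are bounded.

(iii) On the strip $\Sigma=\mathbb R\times[1/(4n),R]$, the derivatives $\partial_t^j\partial_r^lv$ with $j+l\le K+1$ are bounded and continuous up to $r=r_0$ from each side. They have no jump if $l\le k+1$. Moreover,

$$[\partial_r^{k+2}v]=\kappa v,\qquad[\partial_r^{k+2}\rho]=2\kappa\rho.\tag{4.2}$$

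Fact (iii) follows by differentiating $v_{rr}=(V-(f_0+g_h)(\rho))v-Dv$ and inducting on $l$.

By (4.1), (i) and (iii), there is a fixed small $t_1\in(0,1/(2n))$ with the following properties. For $|t|\le t_1$ we have $|\rho_t(t,r_0)|\ge1/(2n)$. If also $|\rho(t,r)-s_0|\le h$, then $1/(2n)\le r\le R/2$ and $|\rho_r(t,r)|\ge1/(4n)$.

Let $|s-s_0|\le h$. By the implicit function theorem, $\{\rho=s,\ |t|\le t_1\}$ is a disjoint union of graphs $r=\gamma(t)$ over $[-t_1,t_1]$. Their number is bounded, because $\rho_{rr}$ is bounded on $\Sigma$. Exactly one graph meets $r=r_0$. It does so once, transversally, at a time $t_s=O(h)$.

Fix a real $\beta\in C_c^\infty(-t_1,t_1)$ equal to $1$ for $|t|\le t_1/2$. Put $\tilde u=\beta u$ and $\tilde v=\beta v$.

**Step 2: a test function.** The real derivative of $N_0(z)=Vz-f_0(|z|^2)z$ at $\tilde u$ is $z\mapsto pz+q\bar z$, where

$$p=V-f_0(|\tilde u|^2)-f_0'(|\tilde u|^2)|\tilde u|^2,\qquad q=-f_0'(|\tilde u|^2)\tilde u^2 .$$

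Put $S=\chi_0(D/\mu)$ and $Az=(Sp)z+(Sq)\bar z$. Since $Sp$ is real, $A$ is symmetric for the pairing

$$(z_1,z_2)=\operatorname{Re}\int_{\mathbb R}\int_0^Rz_1\bar z_2\,dr\,dt .$$

For $M\ge2$ let $\|z\|_{(M)}=\sup_{t,\,0<r\le R}\langle\sqrt\lambda\,t\rangle^M|z(t,r)|$. Let $c$ be a complex number of modulus one, to be chosen in Step 5, and define

$$\psi_0(t,r)=c\int e^{-i(\lambda+\sigma\sqrt\lambda)t}\sin\Big(r\sqrt{\lambda+\sigma\sqrt\lambda}\Big)\eta(r_0\sigma)\,d\sigma .$$

Then $(D+\partial_r^2)\psi_0=0$ and $\psi_0(t,0)=0$. By the choice of $\lambda$, for $t=O(h)$,

$$\psi_0(t,r_0)=cb_0+o(1),\qquad b_0=\int\cos(r_0\sigma/2)\eta(r_0\sigma)\,d\sigma>0.\tag{4.3}$$

Let $J=6m$. For $0\le\nu<J$ define

$$\psi_{\nu+1}(\cdot,r)=\int_0^R\Gamma(D,r,y)(A\psi_\nu)(\cdot,y)\,dy,\qquad\Gamma(\tau,r,y)=\frac{e^{i\sqrt\tau|r-y|}-e^{i\sqrt\tau(r+y)}}{2i\sqrt\tau},$$

where $\sqrt\tau=i\sqrt{|\tau|}$ for $\tau<0$. Inductively, $\psi_\nu$ and $A\psi_{\nu-1}$ have time frequencies in $\{||\tau|-\lambda|\le(2\nu+1)\mu\}$. So the definition makes sense, and

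$$(D+\partial_r^2)\psi_{\nu+1}=A\psi_\nu,\qquad\psi_{\nu+1}(t,0)=0.\tag{4.4}$$

We claim that for every $M$,

$$\|\psi_\nu\|_{(M)}+\lambda^{-1/2}\|\partial_r\psi_\nu\|_{(M)}\lesssim_M\lambda^{-\nu/4}.\tag{4.5}$$

For $\nu=0$, integrate by parts in $\sigma$. For the inductive step, note that $|\partial_\tau^j\partial_r^l\Gamma|\lesssim\lambda^{(l-1-j)/2}$ when $|\tau|\simeq\lambda$, $r,y\le R$ and $l\le1$. Cut $\partial_r^l\Gamma$ off smoothly to $||\tau|-\lambda|\lesssim\mu$. Its time kernel is then $O(\mu\lambda^{(l-1)/2}\langle\sqrt\lambda\,t\rangle^{-M})$. Convolution with this kernel has norm $O(\lambda^{l/2}\mu/\lambda)$ for $\|\cdot\|_{(M)}$. Since $\mu/\lambda=\lambda^{-1/4}$, this proves (4.5).

The test function is $\psi=\sum_{\nu=0}^J\psi_\nu$. It satisfies

$$(D+\partial_r^2-A)\psi=-A\psi_J,\qquad\|A\psi_J\|_{(2)}\lesssim\mu^{-2m}.\tag{4.6}$$

The integral to be evaluated is

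$$\mathcal I=\big(\beta g_h(\rho)v,\ \psi\big).$$

**Step 3: the equation makes $\mathcal I$ small.** Let $w=\tilde v-S\tilde v$. By (i), each of $\tilde u-S\tilde u$, $p-Sp$ and $q-Sq$ is $O(\mu^{2-m})$. Taylor's formula gives

$$rN_0(\tilde u)=rN_0(S\tilde u)+Aw+O(\mu^{4-2m}).$$

Therefore, on $\mathbb R\times(0,R)$,

$$(D+\partial_r^2)\tilde v=rN_0(S\tilde u)+Aw-\beta g_h(\rho)v+e+O(\mu^{4-2m}),\tag{4.7}$$

where the cutoff error $e$ is bounded and vanishes for $|t|\le t_1/2$. By (4.5), $(e,\psi)=O(\lambda^{-\infty})$.

If $\|\partial_t^jz\|_\infty\lesssim_j\mu^j$ for all $j$, the part of $z$ with frequencies $|\tau|\simeq\lambda$ is $O(\lambda^{-\infty})$. So are the time integrals of $z$ against $\bar\psi$ and $\bar\psi_r$. This applies to $rN_0(S\tilde u)$, because $f_0$ is a fixed smooth function. By (ii), it also applies to $\tilde v(\cdot,R)$ and $\tilde v_r(\cdot,R)$.

Pair (4.7) with $\psi$ and integrate by parts. The boundary terms at $R$ are $O(\lambda^{-\infty})$, and those at $0$ vanish. The time frequencies of $S\tilde v$ and $\psi$ are disjoint. So the left side equals $(w,(D+\partial_r^2)\psi)+O(\lambda^{-\infty})$. The symmetry of $A$ and (4.6) now give

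$$|\mathcal I|\lesssim\mu^{4-2m}=\lambda^{-(6m-12)/4}.\tag{4.8}$$

**Step 4: derivatives of the test function.** Write $\psi_\nu=e^{-i\lambda t}\alpha_\nu^++e^{i\lambda t}\alpha_\nu^-$, where $\alpha_\nu^\pm$ have time frequencies $O(\mu)$. Put $\alpha^\pm=\sum_\nu\alpha_\nu^\pm$. By (4.5),

$$\alpha^+=e^{i\lambda t}\psi_0+O(\lambda^{-1/4}),\qquad\alpha^-=O(\lambda^{-1/4}).\tag{4.9}$$

We claim that on $\Sigma$, for $j+l\le K$,

$$|\partial_t^j\partial_r^l\alpha_\nu^\pm|\lesssim\mu^{j+l},\qquad [\partial_t^j\partial_r^l\alpha_\nu^\pm]=\begin{cases}0,&l\le k+1,\\ O(\mu^{j+l-k-2}),&l\ge k+2.\end{cases}\tag{4.10}$$

For $l\le1$ this follows from (4.5) and Bernstein's inequality. For larger $l$ we induct, using (4.4) in the form

$$\partial_r^2\alpha_\nu^\pm=-(D\pm\lambda)\alpha_\nu^\pm+(Sp)\alpha_{\nu-1}^\pm+(Sq)\overline{\alpha_{\nu-1}^\mp},\qquad\alpha^\pm_{-1}=0 .$$

Apply $\partial_t^j\partial_r^{l-2}$. The first term obeys the required bounds because $\lambda\le\mu^2$. By (iii), the derivatives of $Sp$ and $Sq$ that occur are bounded. They can jump only after at least $k$ differentiations in $r$. In that case at most $j+l-2-k$ derivatives fall on $\alpha_{\nu-1}^\pm$. All other jumps are covered by the inductive hypothesis. This proves (4.10).

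**Step 5: the crossing makes $\mathcal I$ large.** Change variables from $r$ to $s=\rho(t,r)$:

$$\mathcal I=\int g_h(s)\operatorname{Re}\sum_{\gamma}\sum_\pm\int e^{\pm i\lambda t}a_\gamma^\pm(t)\,dt\,ds.\tag{4.11}$$

Here $\gamma$ runs over the graphs forming $\{\rho=s\}$, and

$$a_\gamma^\pm(t)=\beta(t)\,b(t)\,\overline{\alpha^\pm(t,\gamma(t))},\qquad b(t)=\frac{v}{|\rho_r|}(t,\gamma(t)).$$

We have $\gamma'=-\rho_t/\rho_r$. So (iii) and (4.10) give $|\partial_t^ja_\gamma^\pm|\lesssim\mu^j$ for $j\le K$, away from the crossing time. After $K$ integrations by parts, a graph that does not meet $r=r_0$ contributes $O((\mu/\lambda)^K)=o(\lambda^{-k-2})$ to the inner sum.

Consider the graph that crosses at $t_s$. The functions $\gamma$ and $\alpha^\pm(t,\gamma(t))$ are $C^{k+1}$, and $b$ is $C^k$. The only discontinuous term in $b^{(k+1)}$ is $(\gamma')^{k+1}\partial_r^{k+1}(v/|\rho_r|)$. By (4.2), the jump of $b^{(k+1)}$ at $t_s$ is $B(t_s)$, where

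$$B(t)=2\kappa\operatorname{sgn}(\rho_t)\,\frac{\rho v}{\rho_r^2}\Big(-\frac{\rho_t}{\rho_r}\Big)^{k+1}\bigg|_{(t,r_0)} .$$

By (4.1) and (iii), $|B(0)|\simeq1$ and $B(t_s)=B(0)+O(h)$. Thus $a_\gamma^\pm$ is $C^k$, and its jumps at $t_s$ satisfy

$$[\partial_t^{k+1}a_\gamma^\pm]=B(t_s)\overline{\alpha^\pm(t_s,r_0)},\qquad[\partial_t^ja_\gamma^\pm]=O(\mu^{j-k-1})\quad(k+1\le j\le K).$$

To check the last bound, expand by the product and chain rules. A jump in a derivative of $b$ or $\gamma$ leaves at most $j-k-1$ derivatives on $\alpha^\pm$. A jump in a derivative of $\alpha^\pm$ is controlled by (4.10).

Integration by parts on both sides of $t_s$ gives

$$\int e^{\pm i\lambda t}a_\gamma^\pm\,dt=e^{\pm i\lambda t_s}\sum_{j=k+1}^{K-1}\Big(\frac{\pm i}\lambda\Big)^{j+1}[\partial_t^ja_\gamma^\pm]+O\big((\mu/\lambda)^K\big).$$

The terms with $j\ge k+2$ are $O(\lambda^{-k-2}\mu/\lambda)$. By (4.3) and (4.9), uniformly for $|s-s_0|\le h$,

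$$\sum_\gamma\sum_\pm\int e^{\pm i\lambda t}a_\gamma^\pm\,dt=\lambda^{-k-2}\big(i^{k+2}B(0)\,\bar c\,b_0+o(1)\big).$$

The number $B(0)$ does not depend on $c$. Choose $c$ so that $i^{k+2}B(0)\bar c=|B(0)|$. Since $g_h\ge0$ and $\int g_h=h^{m+1}$, formula (4.11) yields

$$\mathcal I\gtrsim h^{m+1}\lambda^{-k-2}=\lambda^{-(5m+4k+13)/4}=\lambda^{-(6m-17)/4}.$$

This contradicts (4.8) for large $\lambda$. ∎

## 5. The Liouville theorem

Let $\mathcal B(r_0,s_0,n)\subset\mathcal P$ be the set of pairs that have a solution of type $(r_0,s_0,n)$.

**Lemma 5.1.** *Each set $\mathcal B(r_0,s_0,n)$ is closed and nowhere dense.*

*Proof.* Suppose uniformly admissible pairs $(V_j,f_j)$ have solutions of this type. Suppose also that $V_j\to V$ uniformly and $f_j\to f$ in $C^\infty_{\rm loc}$, with $(V,f)$ admissible. By Lemmas 2.1 and 3.1(a), a subsequence of the solutions converges to a nonradiative solution, weakly at each time and in $C^1_{\rm loc}(\mathbb R\times(0,\infty))$. All conditions defining the type pass to the limit. In particular $\mathcal B=\mathcal B(r_0,s_0,n)$ is closed.

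Suppose $\mathcal B$ contains a neighborhood of $(V_0,f_0)$. Then for some $k\ge2$ and $\varepsilon_0>0$ it contains every $(V_0+W,f_0+g)$ with

$$W\in C_c^\infty(r_0/2,2r_0),\qquad g\in C_c^\infty(s_0/2,2s_0),\qquad\|W\|_{C^{k-1}},\ \|g\|_{C^{k-1}}<\varepsilon_0 .$$

Take $W=\varepsilon\zeta(r)(r-r_0)_+^k$, where $\zeta\in C_c^\infty(r_0/2,2r_0)$ equals $1$ near $r_0$ and $\varepsilon>0$ is small and fixed. Apply the first paragraph to mollifications of $W$. It shows that $(V_0+W,f_0+g_h)$ has a solution of the given type for every small $h$. This contradicts Proposition 4.1. ∎

Let $\mathcal G_1$ be the complement of the union of the sets $\mathcal B(r_0,s_0,n)$ over rational $r_0,s_0>0$ and $n\in\mathbb N$. By Baire's theorem it is a dense $G_\delta$. The next proposition implies Theorem 2.

**Proposition 5.2.** *Let $(V,f)\in\mathcal G_1$. A nonradiative solution is a standing wave on any open time interval $I$ on which it is bounded in $H^1$.*

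*Proof.* By Lemma 3.1 and (2.1), $\rho$ is smooth for $r>0$ and continuous on $I\times[0,\infty)$. It tends to zero as $r\to\infty$, uniformly in $t$. Suppose the open set $O=\{\rho_t\ne0\}\subset I\times(0,\infty)$ is nonempty.

We first show that $\rho_r$ does not vanish identically on $O$. Otherwise $\rho_{tr}=0$ on $O$, so a nonempty time slice of $O$ is both open and closed, and equals $(0,\infty)$. On that slice $\rho$ is constant, hence zero. Since $\rho\ge0$, this forces $\rho_t=0$ there, a contradiction.

By Sard's theorem we can therefore choose $(t_*,r_*)\in O$ so that $s_*=\rho(t_*,r_*)$ is a positive regular value of $\rho(t_*,\cdot)$ on $(0,\infty)$, different from $\rho(t_*,0)$. For all $(t,s)$ near $(t_*,s_*)$ we then have

$$\inf_{r>0}\Big(|\rho(t,r)-s|+\min\big(r,|\rho_r(t,r)|\big)\Big)>0 .$$

The map $(t,r)\mapsto(\rho(t,r),r)$ is a local diffeomorphism at $(t_*,r_*)$. So there is a nearby $(t_0,r_0)$ for which both $r_0$ and $s_0=\rho(t_0,r_0)$ are rational. Then $u(t_0+\cdot)$ has type $(r_0,s_0,n)$ for large $n$, which is excluded.

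Thus $\rho$ is independent of $t\in I$. By (2.1), $\partial_r\operatorname{Im}(\bar vv_r)=-\frac12\partial_t|v|^2=0$. Since $v(t,0)=0$, we get $\operatorname{Im}(\bar vv_r)=0$. On a component of $\{r>0:\rho(r)>0\}$ it follows that $v=e^{i\theta(t)}q(r)$ with $q$ real. Equation (2.1) shows that $\theta'=\omega$ is constant and that

$$q''=(\omega+V-f(\rho))q.\tag{5.1}$$

Extend $q$ to $[0,\infty)$ by this linear equation. Its zeros are simple and isolated. At an endpoint $b\in(0,\infty)$ of the component, $v_r(t,b)=e^{i\theta(t)}q'(b)\ne0$. So another component adjoins at $b$. Continuity of $v_r$ shows that its phase factor is $\pm e^{i\theta(t)}$, and uniqueness for (5.1) gives $v=e^{i\theta}q$ there too. Continuing in both directions proves this identity for all $r$. ∎

## 6. Standing waves of a given energy

Let $(V,f)\in\mathcal P$, and let $Q\in H^1$ be a nonzero real radial solution of (1.2). Then $Q\in H^2$, since $N(Q)\in L^2$. The function $q=rQ$ solves (5.1) and tends to zero, and $\int_0^\infty r|V-f(Q^2)|\,dr<\infty$. Under this integrability condition, (5.1) has a fundamental system asymptotic to the standard one for $q''=\omega q$. Together with uniqueness at $r=0$, this gives

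$$\omega>0,\qquad Q(0)\neq0,\qquad rQ(r)\sim a\,e^{-\sqrt\omega\,r}\ \text{ with }a\ne0.\tag{6.1}$$

Let $Y=(H^2_{\rm rad}(\mathbb R^3;\mathbb R)\setminus\{0\})\times(0,\infty)$. For $\mathbf p=(V,f)$, let $\Phi_{\mathbf p}:Y\to L^2_{\rm rad}$ be the left side of (1.2). We write $\mathbf p+\varepsilon W$ for $(V+\varepsilon W,f)$.

**Proposition 6.1.** *For $\mathbf p$ in a dense $G_\delta$ set $\mathcal G_2$, the set $\Phi_{\mathbf p}^{-1}(0)$ is a one-dimensional submanifold of $Y$, possibly empty, and $E$ is not constant on any nontrivial arc in it.*

*Proof.* The map $\Phi_{\mathbf p}$ is smooth and is affine in $\mathbf p$. Its derivatives are jointly continuous in $(\mathbf p,Q,\omega)$. The operator $\partial_Q\Phi_{\mathbf p}$ is $-\Delta+\omega$ plus a bounded real potential tending to zero. It is therefore self-adjoint and Fredholm of index zero, and its radial kernel has dimension at most one. Let $Z\subset\mathcal P\times Y$ be the joint zero set. It is second countable.

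*Generically all zeros are regular.* Let $(\mathbf p_0,y_0)\in Z$ with $y_0=(Q_0,\omega_0)$. Since $Q_0\neq0$ almost everywhere, there is a real radial $W\in C_c^\infty$ such that

$$\operatorname{Ran}d\Phi_{\mathbf p}(y)+\mathbb R\,WQ=L^2_{\rm rad}$$

at $(\mathbf p_0,y_0)$. This persists on an open neighborhood $\mathcal U\times Y_0$. For $\mathbf p\in\mathcal U$, the pairs $(\varepsilon,y)$ with $\varepsilon$ small, $y\in Y_0$ and $\Phi_{\mathbf p+\varepsilon W}(y)=0$ form a smooth surface. Apply Sard's theorem to its projection onto $\varepsilon$. For almost every small $\varepsilon$, all zeros of $\Phi_{\mathbf p+\varepsilon W}$ in $Y_0$ are regular.

Let $Y_1\subset Y_0$ be a closed ball about $y_0$. The set of $\mathbf p\in\mathcal U$ having a nonregular zero in $Y_1$ is relatively closed. Indeed, zeros satisfy $Q=-(\omega-\Delta)^{-1}N(Q)$, so compactness of $H^2_{\rm rad}\subset L^6$ gives convergent subsequences. This set is therefore nowhere dense. Countably many sets $\mathcal U\times\operatorname{int}Y_1$ cover $Z$. So outside a meager set of $\mathbf p$, all zeros are regular and form a one-dimensional manifold.

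*Generically the energy is nowhere locally constant.* By the implicit function theorem, the regular part of $Z$ is covered by countably many charts $(Q,\omega)(\mathbf p,\sigma)$, with $\sigma\in(-1,1)$. Each chart is continuous, injective in $\sigma$, and smooth in $(\varepsilon,\sigma)$ along lines $\mathbf p+\varepsilon W$.

Fix a chart and an open interval $J$ with rational endpoints. The set of $\mathbf p$ for which $E(Q(\mathbf p,\sigma))$ is constant on $J$ is relatively closed. It suffices to show that it has empty interior.

Suppose it contains an open set, and put $M=\|Q\|_2^2$. By (1.2), $\partial_\sigma E+\omega\,\partial_\sigma M=0$, so $M$ is also independent of $\sigma\in J$ on that set. Differentiating along $\mathbf p+\varepsilon W$ and using (1.2) again gives

$$\int WQ_\sigma^2\,dx=\partial_\varepsilon E+\omega_\sigma\,\partial_\varepsilon M .$$

The derivatives $\partial_\varepsilon E$ and $\partial_\varepsilon M$ do not depend on $\sigma\in J$. This holds for all real radial $W\in C_c^\infty$.

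If $\omega_\sigma$ is constant on $J$, then so is $Q_\sigma^2$. By ODE uniqueness $Q_\sigma$ takes at most two values, contradicting injectivity. Otherwise, choose three points of $J$ with distinct frequencies. The three functions $Q_\sigma^2$ are then linearly dependent. This contradicts their distinct decay rates in (6.1). ∎

We set $\mathcal G=\mathcal G_1\cap\mathcal G_2$.

## 7. Proof of Theorem 1

**Step 1: $u$ has finite size.** If $f_*$ is bounded above, the conservation laws bound $u$ in $H^1$. Otherwise $W=V-f(\rho)+\rho$ is bounded, and we use a localized virial identity as in [OT].

Choose a smooth radial $a$ with $a=r^2$ for $r\le1$, with $a''\le2$, and with $a$ constant for large $r$. The function $\mathcal V(t)=\int a\rho\,dx$ is bounded, and

$$\mathcal V''=4\int a''|u_r|^2-\int(\Delta^2a)\rho-\int(\Delta a)\rho^2+2\int W\operatorname{div}(\rho\nabla a).$$

Energy conservation gives $\int\rho^2=2\|\nabla u\|_2^2+O(1)$. The radial bound gives $\int_{r>1}\rho^2\lesssim\|\nabla u\|_2$. Hence

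$$\mathcal V''\le-4\|\nabla u\|_2^2+C(1+\|\nabla u\|_2)\le-\|\nabla u\|_2^2+C'.$$

Integrating against translates of a fixed nonnegative bump function shows that $\sup_{T\ge0}\int_T^{T+1}\|\nabla u\|_2^2\,dt<\infty$.

**Step 2: $u$ is bounded in $H^1$.** Suppose $\|u(t_j')\|_{H^1}\to\infty$. By Step 1 there are a constant $A_0$ and times $t_j\in[t_j'-1,t_j']$ with $\|u(t_j)\|_{H^1}\le A_0$. Put $u_j=u(t_j+\cdot)$ and fix $A>A_0$. Let $T_j\in(0,1]$ be the first positive time with $\|u_j(T_j)\|_{H^1}=A$. We may assume that $T_j\to T$.

By the local theory, the $u_j$ are bounded in $H^1$ on a neighborhood of $[0,T]$. By Lemma 2.1 and Proposition 5.2, a subsequence converges there in $C_tL^4$ to a standing wave $U$. Thus

$$\lim_j\|u_j(T_j)\|_4=\|U(T)\|_4=\|U(0)\|_4\lesssim A_0 .$$

The conservation laws now give $A^2\le C(1+A_0^4)$, with $C$ independent of $A$. This is false for large $A$.

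It follows that $u_+\in H^1$ and $e^{-it\Delta}u(t)\rightharpoonup u_+$ in $H^1$. Put $w(t)=u(t)-e^{it\Delta}u_+$.

**Step 3: strong convergence along subsequences.** Let $t_j\to\infty$. By Lemma 2.1 and Proposition 5.2, a subsequence of $u_j=u(t_j+\cdot)$ converges to a standing wave $U$. In particular $w(t_j)\rightharpoonup U(0)$ in $H^1$. We show that this convergence is strong in $\dot H^1$.

Work on the line $r\in\mathbb R$. Put $H_j=\partial_r(rN(u_j))$ and $H=\partial_r(rN(U))$. Then

$$|H_j|\lesssim\big(\langle r\rangle^{-4}+|u_j|^2\big)\big(|u_j|+|v_j|+|\partial_rv_j|\big).$$

The second factor is bounded in $L^2(dr)$, by Hardy's inequality. With $d_j(t)=1+\|u_j(t)\|_\infty$, we obtain

$$\|\langle r\rangle^2H_j(t)\|_{L^1(dr)}\lesssim d_j(t),\qquad\|H_j(t)\|_{L^2(dr)}\lesssim d_j(t)^2.\tag{7.1}$$

The $d_j$ are uniformly bounded in $L^{8/3}$ on unit intervals. Also $H_j\to H$ in distributions on $r\ne0$. Hence $H_j\rightharpoonup H$ in $L^{4/3}_{\rm loc}(\mathbb R^2)$.

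Fix $\varepsilon>0$ and let $P=1-\chi_0(-i\partial_r/\varepsilon)$. The kernel $\mathcal L_t(x)$ of $Pe^{it\partial_r^2}$ is $O(|t|^{-1/2})$. For $|t|\ge1$ and $|x|\le\varepsilon|t|$ it decays rapidly in $t$, by nonstationary phase. Thus

$$|\mathcal L_t(x-y)|\lesssim_\varepsilon|t|^{-1/2}\langle t\rangle^{-2}\langle x\rangle^2\langle y\rangle^2.\tag{7.2}$$

Let $z_j=\partial_r(rw(t_j))$ and $\hat z_j=\partial_r\big(r(u(t_j)-e^{it_j\Delta}u(0))\big)$. Duhamel's formula gives

$$z_j=i\int_0^\infty e^{-is\partial_r^2}H_j(s)\,ds,\qquad\hat z_j=-i\int_{-t_j}^0e^{-is\partial_r^2}H_j(s)\,ds,$$

where the first integral converges weakly. The difference $z_j-\hat z_j$ is the free evolution, at time $t_j$, of a fixed $L^2$ function. Since $e^{-it_j\partial_r^2}z_j\rightharpoonup0$, we have $\langle Pz_j,z_j-\hat z_j\rangle\to0$. Therefore

$$\langle Pz_j,z_j\rangle=-\int_0^\infty\!\!\int_{-t_j}^0\iint\mathcal L_{s'-s}(x-y)H_j(s,y)\overline{H_j(s',x)}\,dx\,dy\,ds'\,ds+o(1).\tag{7.3}$$

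By (7.1) and (7.2), the absolute spatial integral is at most a constant times

$$|s|^{-1/4}\langle s\rangle^{-1}d_j(s)\cdot|s'|^{-1/4}\langle s'\rangle^{-1}d_j(s').$$

So the region where $|s|$ or $|s'|$ is very small or very large contributes little, uniformly in $j$. For the remaining times $\mathcal L$ is bounded, and (7.1) makes the contribution of large $|x|$ or $|y|$ uniformly small. On the remaining compact region, $H_j\otimes\bar H_j\rightharpoonup H\otimes\bar H$ in $L^{4/3}$.

Thus (7.3) converges to the same integral with $H$ in place of $H_j$ and $-\infty$ in place of $-t_j$. Since $U$ is nonradiative, that expression equals $\langle Pz,z\rangle$, where $z=\partial_r(rU(0))$. The $L^2$ bounds give $\langle(1-P)z_j,z_j\rangle=O(\varepsilon^2)$, and likewise for $z$. Letting $\varepsilon\to0$ gives $\|z_j\|_2\to\|z\|_2$, which proves strong convergence.

**Step 4: the profile is unique.** Let $\Omega$ be the set of limit points of $w(t)$ in $\dot H^1$ as $t\to\infty$. By Step 3 and the continuity of $w$, it is nonempty, compact and connected, and it attracts $w(t)$. It is bounded in $H^1$.

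Each element of $\Omega$ has the form $e^{i\vartheta}Q$, with $Q$ a real solution of (1.2). We normalize $Q$ by $Q(0)\ge0$. Along a corresponding sequence, $u(t_j)\to e^{i\vartheta}Q$ in $L^4$, and

$$\|\nabla u(t_j)\|_2^2=\|\nabla w(t_j)\|_2^2+\|\nabla u_+\|_2^2+o(1).$$

So all these profiles have the same energy, $E(Q)=E(u)-\|\nabla u_+\|_2^2$.

The map $e^{i\vartheta}Q\mapsto(Q,\omega)\in Y$ is continuous on $\Omega\setminus\{0\}$. Indeed, testing (1.2) against a fixed function gives continuity of $\omega$. Convergence in $\dot H^1\subset L^6$ gives convergence of $N$ in $L^2$. Since $\omega>0$, equation (1.2) gives convergence in $H^2$. Then the nonzero values at the origin converge, and so do the phases.

The normalized profiles therefore form a compact connected set $\Omega'\subset\dot H^1$. Suppose it has more than one point. By the boundary bumping theorem, every neighborhood of a point in such a set contains a connected subset with more than one point. Choose such a subset avoiding $0$. Its image in the one-dimensional manifold $\Phi_{\mathbf p}^{-1}(0)$ contains an arc on which $E$ is constant. This contradicts Proposition 6.1. Hence $\Omega'=\{Q\}$.

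**Step 5: the phase.** If $Q=0$, then $w(t)\to0$ in $\dot H^1$, and we may take $\theta(t)=\omega t$ for any $\omega$. Otherwise let $\ell(t)=\langle u(t),Q\rangle$. This function is $C^1$, and

$$i\ell'=\langle u,-\Delta Q\rangle+\langle N(u),Q\rangle .$$

Along any sequence with $w(t_j)\to e^{i\vartheta}Q$, we have $\ell(t_j)\to e^{i\vartheta}\|Q\|_2^2$ and $\ell'(t_j)\to i\omega e^{i\vartheta}\|Q\|_2^2$. So for large $t$, $\ell$ has a $C^1$ argument $\theta$. It satisfies $\theta'\to\omega$, and $w(t)-e^{i\theta(t)}Q\to0$ in $\dot H^1$.

In both cases, interpolation with the $L^2$ bound gives convergence in $\dot H^s$ for $0<s\le1$. ∎
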